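# One forbidden pattern suffices: non-D-finite classes of permutations and inversion sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of permutations avoiding a single pattern need not be P-recursive, answering a question of Gessel. This happens for every pattern of length at least five whose first four entries are $3,1,2,4$. For the pattern $12453$, a symmetry of $31245$, the number of avoiders is $(9+4\sqrt2)^n\exp(-\Theta(n^{1/5}))$; the exponent had been conjectured to be $1/3$. We also determine exactly which patterns of length three give a D-finite generating function for inversion sequences.

## 1. Introduction

Let $s_n(q)$ be the number of permutations of length $n$ avoiding the pattern $q$. Let $I_n(\omega)$ be the set of inversion sequences $e_1\cdots e_n$, with $0\le e_i<i$, that avoid the word $\omega$.

Chen and Lin [CL] study inversion sequences avoiding $201$, $210$ and possibly further patterns, and translate several such classes into permutation classes. The largest of their classes has an algebraic generating function [Pa]. A basic question behind such work is which avoidance classes admit exact formulas at all. The usual precise version asks whether the generating function is *D-finite*, that is, satisfies a linear differential equation with polynomial coefficients. Equivalently, one asks whether the counting sequence is P-recursive.

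### Previous results

Gessel [Ge] proved that $s_n(12\cdots k)$ is P-recursive and asked about other patterns. Noonan and Zeilberger [NZ] conjectured P-recursiveness for every finite set of forbidden patterns. Garrabrant and Pak [GP1] disproved this with a very large set, and Zinn-Justin [ZJ] recently did so with the pair $\{4123,4312\}$.

These results do not settle the case of one pattern; see [Va]. For one pattern, the strongest negative results I know of prove non-algebraicity [B3]. Numerical work predicts stretched exponential factors for $1324$ [CG] and for several patterns of length five [CCGI]. For $12453$, Bóna [B2] found the growth rate $9+4\sqrt2$. Úlfarsson [Ul] computed the counts up to $n=150$ and conjectured a factor $\exp(-\kappa n^{1/3})$.

For inversion sequences, every pattern of length three has a polynomial-time enumeration [CMSW, MS, Te]. Britt and Beaton [BB] list $010$, $100$, $120$, $201$ and $210$ among the cases whose generating functions are not known, or not believed, to be algebraic.

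### New results

Write $\alpha\oplus\beta$ for $\alpha$ followed by a copy of $\beta$ on larger values. The growth rate $\operatorname{gr}(q)=\lim s_n(q)^{1/n}$ exists and is finite, and $s_n(q)\le \operatorname{gr}(q)^n$ for all $n$ [Ar, MT]. Throughout, $c$ and $C$ denote positive constants that may depend on the pattern and change from line to line.

**Theorem 1.** *Let $\beta$ be any nonempty permutation, and put*
$$q=3124\oplus\beta,\qquad \mu=\Big(\sqrt8+\sqrt{\operatorname{gr}(1\oplus\beta)}\Big)^2 .$$
*Then $\operatorname{gr}(q)=\mu$ and $s_n(q)\le C\mu^n\exp(-cn^{1/5})$. The series $\sum s_n(q)z^n$ is not D-finite.*

This gives at least $(k-4)!$ such patterns of each length $k\ge5$.

**Theorem 2.** *If $\beta$ is increasing, or $\beta=231$, then $s_n(3124\oplus\beta)=\mu^n\exp(-\Theta(n^{1/5}))$. In particular,*
$$s_n(12453)=s_n(31245)=(9+4\sqrt2)^n\exp\big(-\Theta(n^{1/5})\big).$$

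**Theorem 3.** *Let $\omega$ be one of the thirteen patterns of length three. Then $\sum|I_n(\omega)|z^n$ is D-finite if and only if $\omega\in\{001,012,021,102\}$. Moreover:*

1. *$|I_n(201)|=|I_n(210)|\asymp(27/2)^n n^{-\alpha}$, where $\alpha=1+2\pi/\arccos(1/4)=5.76679\ldots$*
2. *$|I_n(120)|^{1/n}\to27/2$, and $|I_n(120)|\le C(27/2)^n\exp(-cn^{1/3})$.*
3. *$|I_n(\omega)|^{1/n}\asymp n/\log n$ for $\omega\in\{010,011,100,101,110\}$.*

Part 1 agrees with a numerical estimate of Kotěšovec (OEIS A263777). The cases $000$ and $011$, counted by the Euler and Bell numbers, are classical. The formula for $\operatorname{gr}(q)$ in Theorem 1 comes from known merge and staircase arguments [B2, CJS, APV]. The new content of that theorem is the subexponential factor and its consequence. The pattern $1324$ is not covered.

### The idea

A $q$-avoider consists of a $3124$-avoider lying below a $(1\oplus\beta)$-avoider. Pushing the two layers a distance $h$ apart costs a factor $\exp(-ch^2/n)$. We show that keeping a $3124$-avoider below height $h$ costs a factor $\exp(-cn/h^{4/3})$. The two costs balance at $h=n^{3/5}$.

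The proof of Theorem 1 uses only Sections 2, 3.1–3.3 and 4.

## 2. A criterion

The following argument is known; compare [BRS, GP2].

**Lemma 4.** *Let $a_n$ be nonnegative integers with $a_n^{1/n}\to\mu\in(0,\infty)$. Then $f(z)=\sum a_nz^n$ is not D-finite if either*

- *(a) $a_n=O(\mu^nn^{-k})$ for every $k$, or*
- *(b) $a_n\asymp\mu^nn^{-\alpha}$ with $\alpha$ irrational.*

*Proof.* A D-finite series with integer coefficients and positive radius of convergence is a G-function. By the theorem of André, Chudnovsky and Katz (see [FR]), it satisfies a differential equation whose singular points are all regular, with rational exponents.

Suppose $f$ is D-finite and put $\rho=1/\mu$. As $z\uparrow\rho$, $f$ is then a finite sum of terms $(\rho-z)^\theta\log^k(\rho-z)\,h(z)$, with $\theta\in\mathbb Q$ and $h$ holomorphic at $\rho$. Expand this sum into monomials $(\rho-z)^\theta\log^k(\rho-z)$. The expansion can be differentiated termwise.

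By Pringsheim's theorem, $f$ is singular at $\rho$. So some monomial that occurs is not a nonnegative integer power of $\rho-z$. The dominant such monomial makes a sufficiently high derivative of $f$ unbounded as $z\uparrow\rho$. This contradicts (a).

Under (b), $f^{(j)}(z)\asymp(\rho-z)^{\alpha-j-1}$ for large $j$. This contradicts the rationality of the exponents. ∎

## 3. Avoiders of 3124 with bounded height

We give each point of a permutation coordinates $(X,Y)$, where $X$ is its position **counted from the right** and $Y$ is its value. Directions such as "southwest" refer to the usual plot.

The *height* of a permutation is $\max(Y-X+1)$. For $\sigma$ of length $m$ this equals $\max_i(i+\sigma_i-m)$. Put
$$b(m,h)=8^{-m}\,\#\{\sigma\text{ of length }m:\ \sigma\text{ avoids }3124\text{ and has height}\le h\},$$
with $b(0,h)=1$. Bóna's formula [B1] for the symmetric pattern $1342$ is
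$$\sum_m s_m(3124)z^m=\frac{32z}{1+20z-8z^2-(1-8z)^{3/2}}.$$
Thus $\operatorname{gr}(3124)=8$ and $\sum_m b(m,\infty)=32/27$.

**Proposition 5.** *For all $m,h\ge1$:*

- *(a) $b(m,h)\le2\exp(-cm/h^{4/3})$;*
- *(b) $b(m,m^{3/5})\ge\exp(-Cm^{1/5})$.*

### 3.1 An encoding by forests

A *forest* will mean a plane forest with an integer $r(v)\ge0$ at each vertex, where $r(v)=0$ at leaves. Working up from the leaves, define
$$a(v)=r(v)+\sum_{v'\text{ child of }v}\ell(v'),\qquad \ell(v)=\max(a(v)-1,0).$$
This is the rule for parking on trees [LP].

The *label* $\ell(f)$ of a forest $f$ is the sum of $\ell$ over its roots. Its size $|f|$ is its number of vertices, and its height is the largest number of vertices on a path from a root to a leaf. Call $f$ *closed* if $a(v)=0$ at every root. Write $[r;f]$ for the tree whose root carries $r$ and has the forest $f$ below it.

**Lemma 6.** *There is a bijection between $3124$-avoiders and closed forests that preserves size and height.*

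The proof uses a scan of the kind found in [Je, Ul] and the minimal boards of Bloom and Elizalde [BE].

*Proof.* Take the smallest southwest-justified Ferrers board containing the points of $\sigma$. Follow its border from the top left to the bottom right. An east step opens a column. A south step places the point of the current row in an open column, and closes that column.

The number of open columns traces a Dyck path whose height is that of $\sigma$. Minimality of the board means that a south step immediately after an east step closes the column just opened. Permutations correspond bijectively to such histories.

The permutation contains $3124$ exactly when some rectangle inside the board contains a $312$. Indeed, such a rectangle lies weakly southwest of a right-to-left maximum, and that maximum cannot belong to the $312$. So avoidance is the following rule:

> When a column is closed, the columns then open to its right must later be closed from left to right.

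By induction, the open columns form consecutive blocks, and the accumulated constraints say exactly that each block must be closed from left to right. An up step of the Dyck path appends a singleton block. A down step closes the first column of some block, say the one with $r$ blocks to its right, and merges the rest of that block with those $r$ blocks. At a peak, $r=0$.

Record each block by the number of open columns to its left. These numbers form a stack. An up step from height $k$ pushes $k$. A down step to height $k$ pops $r$ entries, which must leave the stack nonempty. It then discards $k$ if $k$ is still present, since that block has become empty.

Now view the Dyck path as a plane forest whose vertices are the matched pairs of steps, and write $r$ on each vertex. We claim that the net effect of the subtree at $v$ is to pop $\ell(v)$ earlier entries. By induction, the subtree pushes one entry, pops $a(v)$ entries, and discards its own entry if $a(v)=0$. This proves the claim.

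A history is legal exactly when the bottom entry is never popped, although it is eventually discarded. This says that $a(v)=0$ at every root. ∎

### 3.2 The critical series and a random walk

For $F=\sum F_\ell u^\ell$, define
$$TF=\sum_{\ell,r\ge0}F_\ell\,u^{\max(\ell+r-1,0)}=\frac{F(u)}{u(1-u)}-\frac{1-u}{u}F(0),$$
$$\Phi_z(F)=\sum_{j\ge0}\big(z+zT(F-1)\big)^j .$$
Forests of height at most $t$, weighted by $z^{|f|}u^{\ell(f)}$, have generating function $\Phi_z^t(1)$. The map $\Phi_z$ is coefficientwise increasing in $z$ and in $F\ge1$. The equation $F=\Phi_z(F)$ is equivalent, by a change of variable, to the functional equation of [BE].

Let $K(u)=\sum_f8^{-|f|}u^{\ell(f)}$, summed over all forests. A closed forest is a sequence of trees $[0;f]$ with $\ell(f)=0$. Hence $1/(1-K(0)/8)=32/27$, so $K(0)=5/4$. All coefficients of $K$ are finite, because adding $\ell$ ancestors with $r=0$ turns label $\ell$ into label $0$ injectively.

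The identity $K=\Phi_{1/8}(K)$ now reads
$$4K^2-(5+26u-27u^2)K+32u(1-u)=0.$$
Therefore
$$K(u)=\tfrac18\Big(5+26u-27u^2+(1-3u)^{3/2}(25-27u)^{1/2}\Big).\tag{1}$$

For a series with nonnegative coefficients, put $\|F\|=F(1/3)$. Then $\|K\|=4/3$, $K'(1/3)<\infty$ and $\|TF\|\le\frac92\|F\|$. Give each forest the *weight* $w(f)=8^{-|f|}3^{-\ell(f)}$.

A *context* is a triple $(f',r,f'')$ consisting of two forests and an integer $r\ge0$. Applying it to a nonempty forest $f$ produces the forest $f'\,[r;f]\,f''$. Give the context probability $\frac18\,3^{1-r}w(f')w(f'')$. These probabilities sum to $\frac18\cdot\frac92\cdot\frac{16}9=1$.

If $\ell(f)\ge1$, applying a context multiplies the weight by the probability of the context, and changes the label by
$$\xi=\ell(f')+\ell(f'')+r-1\ge-1.$$
We have $\mathbb E(3u)^\xi=K(u)^2/(8u(1-u))$, which is the ratio of the two roots of the quadratic above. So (1) gives
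$$M(s):=\mathbb E s^\xi=1+\big(\tfrac34+o(1)\big)(1-s)^{3/2}\qquad(s\uparrow1).$$
In particular, $\mathbb E\xi=0$.

Consider the random walk with independent steps distributed as $\xi$. Let $\tau_x$ be the first time it is $x$ below its starting point. This time is almost surely finite. Since $\xi\ge-1$, it is a sum of $x$ independent copies of $\tau_1$.

Optional stopping gives $\mathbb E\,M(s)^{-\tau_1}=s$ for $0<s<1$. Hence $1-\mathbb E\lambda^{\tau_1}\sim c(1-\lambda)^{2/3}$ as $\lambda\uparrow1$. Karamata's Tauberian theorem for monotone sequences gives, for $t\ge1$,
$$\mathbb P(\tau_1>t)\asymp t^{-2/3},\qquad \mathbb E\min(\tau_x,t)\le Cxt^{1/3}.\tag{2}$$
Markov's inequality, and the independence of the $x$ summands, then give
$$\mathbb P(\tau_x>t)\le Cxt^{-2/3},\qquad \mathbb P(\tau_x\le t)\le\exp(-cxt^{-2/3}).\tag{3}$$

### 3.3 Proof of Proposition 5(a)

We may assume that $h$ is an integer.

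**A linear estimate.** Put $LF=K^2\,TF/8$ and $N(F)=\sum_{0\le t<h}\|L^tF\|$. In the basis $(3u)^\ell$, the operator $L$ is a sub-Markov transition kernel. From a state $\ell\ge1$ it takes a step $\xi$. From state $0$ it has total mass $\|L1\|=5/9$.

Splitting at the first visit to $0$ and using (2), we obtain, for $F\ge0$,
$$N(F)\le Ch^{1/3}F'(1/3)+\|F\|\,N(1).$$
In particular,
$$N(1)\le1+N(L1)\le Ch^{1/3}+\tfrac59N(1).$$
Since $N(1)\le h$ is finite, it follows that $N(1)\le Ch^{1/3}$. Consequently
$$N\big(K(K-1)\big)\le Ch^{1/3}.\tag{4}$$

**The nonlinear iteration.** Let $z=(1+\varepsilon)/8$ and write $\Phi_z^t(K)=K+E_t$. Then $E_0=0$ and $E_t\ge0$. With $D_t=\varepsilon(1-1/K)+zTE_t\ge0$, we have
$$K+E_{t+1}=\sum_{j\ge0}K^{j+1}D_t^j.$$
Put $\eta_t=\varepsilon+\|E_t\|$. As long as $\eta_t$ is below a small absolute constant, this gives
$$E_{t+1}=LE_t+\varepsilon K(K-1)+R_t,\qquad R_t\ge0,\quad\|R_t\|\le C\eta_t^2 .$$
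The operator $L$ does not increase norms. So, by (4), there is an absolute constant $C_1$ such that
$$\eta_t\le C_1\varepsilon h^{1/3}+C_1\sum_{j<t}\eta_j^2\qquad(t\le h),$$
provided the earlier $\eta_j$ are small.

Take $\varepsilon=c_1h^{-4/3}$, where $c_1\le1/(4C_1^2)$ is a sufficiently small constant. Induction gives $\eta_t\le2C_1\varepsilon h^{1/3}=2C_1c_1/h$ for all $t\le h$.

Closed forests have label $0$, so Lemma 6 yields
$$b(m,h)(1+\varepsilon)^m\le\|\Phi_z^h(1)\|\le\|K+E_h\|\le2.$$
This proves (a). ∎

### 3.4 Proof of Proposition 5(b)

We construct many low forests with marked leaves. This bounds a factorial moment of the size from below.

Call a context *$H$-tall* if one of its two forests has height greater than $H$. Let $d_t=\|K-\Phi_{1/8}^t(1)\|$. The definition of $\Phi$ gives
$$\frac1{4/3-d_{t+1}}-\frac34\le\frac9{16}d_t,$$
that is, $1/d_{t+1}\ge1/d_t+3/4$. Hence
$$\mathbb P(\text{a context is $H$-tall})\le C/H.\tag{5}$$
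Applying $t$ contexts, none of them $H$-tall, increases the height by at most $H+t$.

For an integer $x\ge1$, call a sequence of contexts *short* if it has at most $C_2x^{3/2}$ terms and none is $C_3x^{3/2}$-tall. Here $C_2$, and then $C_3$, are sufficiently large absolute constants. We need three facts about the label walk under independent random contexts.

**Descending.** *If $0\le y'\le y\le16x$, then with probability at least $1/2$ the walk from $y$ first reaches $y'$ by a short sequence.*

This follows from (3) and (5).

**Waiting.** *Let $x$ be even and $0\le t\le cx^{3/2}$. With probability at least $1/2$, the first $t$ contexts form a short sequence and keep the walk from $x$ inside $(x/2,8x]$.*

By (3), reaching $x/2$ within $t$ steps has probability at most $1/8$ if $c$ is small. The walk stopped at $0$ is a nonnegative martingale, so it exceeds $8x$ with probability at most $1/8$. Tall contexts are controlled by (5).

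**Starting.** *With probability at least $c/x$, the walk from $1$ reaches $x$ before $0$ by a short sequence.*

Put $t=\lceil Ax^{3/2}\rceil$. By (2), there are absolute constants $B\in\mathbb N$ and $c_0>0$ such that $\mathbb P(2t<\tau_1\le Bt)\ge c_0t^{-2/3}$. We exclude two events.

- The event that $\tau_1>2t$ and the label at time $t$ is below $x$. It has probability at most $\mathbb P(\tau_1>t)\,\mathbb P(\tau_x>t)\le CA^{-2/3}t^{-2/3}$.
- The event that one of the first $\min(\tau_1,Bt)$ contexts is $At$-tall. By (2) and (5), it has probability at most $CA^{-1}t^{-2/3}$.

For a large constant $A$, probability at least $c_0t^{-2/3}/2$ remains. On the remaining event the walk visits $x$ on its way down to $0$, because $\xi\ge-1$. This proves the third fact.

**Marked forests.** A *$j$-marked forest* is a forest with a set of $j\ge1$ marked leaves. Its weight is that of the underlying forest. Contexts carry no marks.

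A marked forest arises in at most one way by applying one context to another marked forest: one must remove the root of the tree that contains all the marks. Call a family of marked forests *free* if no member is obtained from another by applying contexts. Starting from a free family, different pairs (member, sequence of contexts) give different marked forests.

Let $x$ be a power of two. Begin with the tree $[2;\text{marked leaf}]$, which has label $1$, and apply *Starting*, stopping at the first visit to $x$. This gives a free family of $1$-marked forests with label $x$, height $O(x^{3/2})$ and total weight at least $c/x$.

Next suppose we have a free family of $j$-marked forests, all with the same even label $y$, of total weight $W$. We double the number of marks as follows, using the facts above with $y$ in place of $x$.

1. Apply *Waiting* with every allowed $t$. This gives distinct marked forests with labels in $(y/2,8y]$ and total weight at least $cy^{3/2}W$.
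2. For each ordered pair $f,f'$ of these, form $[1;f]\,[1;f']$. Its weight is $w(f)w(f')/64$ and its label lies in $(y,16y]$. Both trees contain marks, so it does not arise by applying a context.
3. Apply *Descending*, stopping at the first visit to $y/2$.

The result is a free family of $2j$-marked forests with label $y/2$ and total weight at least $c_2y^3W^2$, for a constant $0<c_2\le1$. The maximum height has grown by $O(y^{3/2})$. The quantity $c_2y^3W/8$ is therefore at least squared at each doubling, and initially it is at least $cx^2$.

Let $j\le x$ be a power of two. Perform $\log_2j$ doublings, descend to label $0$, and add a root with $r=0$. We obtain distinct $j$-marked closed forests. The bounds on the height increments form a geometric series, so the heights are at most $C_4x^{3/2}$. Thus
$$\sum_m\binom mj\,b(m,C_4x^{3/2})\ge(cx^2)^jx^{-3}.\tag{6}$$

**Extracting one size.** Given a large $h$, let $x$ be the largest power of two with $C_4x^{3/2}\le h$. Let $j$ be a power of two in $[\log h,2\log h)$, and put $V=h^{4/3}\asymp x^2$. Since $\binom mj\le(em/j)^j$, inequality (6) gives a constant $\delta>0$ with
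$$\sum_m\Big(\frac m{jV}\Big)^jb(m,h)\ge\delta^j .$$

The terms with $m<\delta jV/2$ contribute at most $\frac{32}{27}(\delta/2)^j\le\delta^j/3$. By part (a), for a large constant $A$ the terms with $m>AjV$ contribute at most $CVe^{-cAj}\le\delta^j/3$. Here we used $V\le e^{4j/3}$. So some $m_0\in[\delta jV/2,AjV]$ satisfies
$$b(m_0,h)\ge e^{-Cj}\ge\exp(-C'm_0/h^{4/3}).$$

Finally, let $m$ be large and $h=m^{3/5}$. Then $m_0=O(m^{4/5}\log m)$, so we can write $m=km_0+m'$ with $0\le m'\le m/2$. Concatenating closed forests gives
$$b(m,m^{3/5})\ge b(m_0,h)^k\,b\big(m',(m')^{3/5}\big)\ge e^{-Cm^{1/5}}\,b\big(m',(m')^{3/5}\big).$$
Iterate this inequality; the exponents are bounded by a geometric series. Bounded values of $m$ are covered by the decreasing permutation, which has height $1$. ∎

## 4. Proof of Theorem 1

Put $\gamma=1\oplus\beta$ and $g=\operatorname{gr}(\gamma)$, so that $q=312\oplus1\oplus\beta$. Call a red–blue colouring of a permutation *good* if:

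- the red points avoid $3124$;
- the blue points avoid $\gamma$;
- no blue point lies southwest of a red point.

**Lemma 7.** *A permutation avoids $q$ if and only if it has a good colouring.*

*Proof.* Suppose a permutation with a good colouring contains $q$, and consider the fourth point of the occurrence. If it is red, so are the first three, giving a red $3124$. If it is blue, so are all later points of the occurrence, giving a blue $\gamma$. Both are impossible.

Conversely, given a $q$-avoider, colour a point blue exactly when there is a $312$ strictly southwest of it. Every point northeast of a blue point is blue. The last point of any $3124$ is blue. A blue $\gamma$ would extend to an occurrence of $q$. So the colouring is good. ∎

### The upper bound

A coloured permutation is determined by its red pattern, its blue pattern, and two colour words. The word $\mathbf x$ lists the colours from right to left, and $\mathbf y$ lists them from bottom to top.

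Let $R_{\mathbf x}(t)$ and $B_{\mathbf x}(t)$ count the red and blue letters among the first $t$ letters of $\mathbf x$, and similarly for $\mathbf y$. A red point $(X,Y)$ has coordinates $(R_{\mathbf x}(X),R_{\mathbf y}(Y))$ in the red pattern.

Choose all $2n$ letters independently, each red with probability $p=\sqrt{8/\mu}$. Then $1-p=\sqrt{g/\mu}$. A given pair of words with $m$ red letters each has probability
$$8^mg^{n-m}\mu^{-n}.\tag{7}$$

Put $d=n^{3/5}$. Call the pair *typical* if $|R_{\mathbf x}(t)-pt|\le d$ and $|R_{\mathbf y}(t)-pt|\le d$ for all $t$. By Hoeffding's inequality, atypical pairs have total probability at most $4n\exp(-2n^{1/5})$.

Consider a red point $(X,Y)$ in a good colouring with typical words. Every blue point below it lies to its right, so $B_{\mathbf y}(Y)\le B_{\mathbf x}(X)$. Hence $(1-p)(Y-X)\le2d$, and
$$R_{\mathbf y}(Y)-R_{\mathbf x}(X)\le p(Y-X)+2d\le\frac{2d}{1-p}.$$
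The red pattern therefore has height at most $Cd$, and its size is at least $pn-d$.

For any pair of words there are at most $8^m$ red patterns and $g^{n-m}$ blue patterns. By (7) and Proposition 5(a),
$$\frac{s_n(q)}{\mu^n}\le4ne^{-2n^{1/5}}+\max_{pn-d\le m\le n}b(m,Cd)\le Ce^{-cn^{1/5}}.$$

### The growth rate

We use a staircase as in [APV]. Fix $a,b\ge1$. Take a grid with columns $1,\dots,k$ from left to right and rows $0,\dots,k$ from top to bottom. In column $i$, put a red $3124$-avoider of size $a$ in row $i$, and a blue $\gamma$-avoider of size $b$ in row $i-1$. Interleave the two colours arbitrarily in each of the $k$ columns and each of the $k-1$ shared rows.

Every resulting colouring is good. Different choices give different permutations, because the grid lines are in fixed positions. Thus
$$s_{k(a+b)}(q)\ge\big(s_a(3124)\,s_b(\gamma)\big)^k\binom{a+b}{a}^{2k-1}.$$
Let $k\to\infty$, and then let $a+b\to\infty$ with $a/(a+b)\to p$. We get
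$$\operatorname{gr}(q)\ge\frac{8^pg^{1-p}}{p^{2p}(1-p)^{2(1-p)}}=\mu .$$
So $\operatorname{gr}(q)=\mu$. By Lemma 4(a), the generating function is not D-finite. ∎

## 5. Proof of Theorem 2

Only the lower bound remains. We keep the notation of Section 4, and construct permutations whose red points lie below the antidiagonal $Y=X$ and whose blue points lie above it.

**Blue patterns.** Define the *depth* of a permutation as $\max(X-Y+1)$. We claim that, for the stated $\beta$,
$$\#\{\gamma\text{-avoiders of length }m\text{ and depth}\le m^{3/5}\}\ge g^me^{-Cm^{1/5}}.\tag{8}$$

For $\gamma=1342$, this is Proposition 5(b) rotated by $180^\circ$.

For $\gamma=12\cdots(k+1)$, Regev [Re] proved that $s_m(\gamma)\asymp k^{2m}m^{-(k^2-1)/2}$, so $g=k^2$. Each avoider is a union of $k$ decreasing sequences, so it is determined by two words on $k$ colours. The colour of a point $(X,Y)$ occurs equally often in the first $X$ letters of one word and the first $Y$ letters of the other.

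Depth greater than $m^{3/5}$ therefore forces some prefix count to differ from its mean by at least $(m^{3/5}-1)/(2k)$. By Hoeffding's inequality, at most $Cmk^{2m}e^{-cm^{1/5}}$ pairs of words do this. This proves (8) for large $m$. The decreasing permutation covers bounded $m$.

**Colour words.** The process
$$Z(t)=R_{\mathbf y}(t)-R_{\mathbf x}(t)=B_{\mathbf x}(t)-B_{\mathbf y}(t)$$
is a symmetric random walk. Its steps are $+1$ and $-1$ with probability $p(1-p)$ each, and $0$ otherwise. For $n\ge2$, let $\mathcal E$ be the event that $Z(n)=0$ and $Z(t)\ge\min(t,n-t)^{3/5}$ for all $t$. We claim that
$$\mathbb P(\mathcal E)\ge e^{-Cn^{1/5}}.\tag{9}$$

Let $\mathcal A$ be the event that $Z(t)\ge t^{3/5}$ for all $t\le n/2$. Fix a large constant $t_0$. Define a law $\mathbb Q$ with independent steps, under which the first $t_0$ steps are $+1$, and step $t>t_0$ is $\pm1$ with probability $p(1-p)\pm\frac12t^{-2/5}$.

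The relative entropy $D(\mathbb Q\|\mathbb P)$ is $O(\sum_{t\le n}t^{-4/5})=O(n^{1/5})$. For $t>t_0$ we have $\mathbb E_{\mathbb Q}Z(t)\ge\frac32t^{3/5}$. So Hoeffding's inequality gives
$$\mathbb Q(\mathcal A)\ge1-\sum_{t>t_0}e^{-t^{1/5}/8}\ge\tfrac12 .$$
The standard entropy inequality $\mathbb Q(\mathcal A)\log(1/\mathbb P(\mathcal A))\le D(\mathbb Q\|\mathbb P)+\log2$ now yields $\mathbb P(\mathcal A)\ge e^{-Cn^{1/5}}$.

Some value of $Z(\lfloor n/2\rfloor)$ carries at least a fraction $1/n$ of this probability. Join one path in $\mathcal A$ with that endpoint to the reversal of another, inserting a zero step if $n$ is odd. This proves (9).

**The construction.** Partition $\{1,\dots,n\}$ into $\{n\}$ and the intervals
$$\{t\le n/2:\ 2^i\le t<2^{i+1}\},\qquad\{t>n/2:\ 2^i\le n-t<2^{i+1}\}\qquad(i\ge0).$$
The parts $J$ satisfy $\sum_J|J|^{1/5}=O(n^{1/5})$. On $\mathcal E$ we have $|J|^{3/5}\le Z(t)$ whenever $t\in J$ and $t<n$.

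Fix a pair of words in $\mathcal E$. For the red pattern, take a skew sum (blocks arranged from northwest to southeast) with one block for each $J$. The block for $J$ consists of the red points with $X\in J$. If it has size $m$, let it be any $3124$-avoider of height at most $m^{3/5}$. Choose the blue pattern in the same way, with blocks counted by (8).

These skew sums avoid $3124$ and $\gamma$ respectively, since neither pattern is a nontrivial skew sum. Forming a skew sum does not change the difference $Y-X$ of a point.

For a red point $(X,Y)$ with $X<n$, we get
$$R_{\mathbf y}(Y)-R_{\mathbf x}(X)+1\le Z(X)=R_{\mathbf y}(X)-R_{\mathbf x}(X),$$
so $Y<X$. For a blue point with $X<n$, we get
$$B_{\mathbf x}(X)-B_{\mathbf y}(Y)+1\le Z(X)=B_{\mathbf x}(X)-B_{\mathbf y}(X),$$
so $Y>X$. Since $Z(n-1)>Z(n)$, the last letter of $\mathbf x$ is red and the last letter of $\mathbf y$ is blue. So the point with $X=n$ is red and also has $Y<X$.

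The antidiagonal thus separates the colours. Hence the colouring is good, and it can be recovered from the uncoloured permutation. By (7), (8), (9) and Proposition 5(b),
$$\frac{s_n(q)}{\mu^n}\ge\mathbb P(\mathcal E)\prod_Je^{-C|J|^{1/5}}\ge e^{-C'n^{1/5}}.\qquad∎$$

## 6. Proof of Theorem 3

The following facts are proved in [CMSW, MS].

- The generating functions for $001$, $012$, $021$ and $102$ are algebraic, hence D-finite.
- $|I_n(201)|=|I_n(210)|$.
- The exponential generating function for $000$ is $(\tan z+\sec z)'$.

Division by $n!$ preserves P-recursiveness, and a D-finite function has finitely many singularities. So the case $000$ is not D-finite. The remaining eight patterns are those in parts 1–3.

### The patterns 201 and 210

Call a weak left-to-right maximum a *record*. A sequence avoids $210$ exactly when its non-records are weakly increasing. Give a sequence in $I_n(210)$ the state $(n-M,M-b)$, where $M$ is its maximum and $b$ is its last non-record, or $0$ if there is none.

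Appending the record $M+j$ makes the step $(1-j,j)$. This is allowed exactly when the new first coordinate is positive. Appending the non-record $b+j$ makes the step $(1,-j)$. This is allowed exactly when the new second coordinate is positive. Here $j\ge0$, so the step $(1,0)$ has two versions.

Let $A_n$ count the $n$-step walks from $(1,1)$ with these steps that stay in the open quadrant. Let $A_n^*$ count those ending at $(2,1)$.

The sequence $01$ has state $(1,1)$, so $|I_n(210)|\ge A_{n-2}$. The sequence $0$ has state $(1,0)$, and translating all states by $(0,1)$ gives $|I_n(210)|\le A_{n-1}$. Every state $(x,y)$ in the quadrant leads to $(2,1)$ via $(1,x+y)$, so $A_n^*\le A_n\le A_{n+2}^*$.

Give the step $(s,t)$ probability $\frac2{27}(\frac94)^s(\frac32)^t$. This equals $\frac16(\frac23)^j$ in both families of steps. The resulting walk has mean zero, all moments finite, variances $4$ and $10$, and covariance $-5$. Differences of steps generate $\mathbb Z^2$, so it is strongly aperiodic.

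For such a walk, with correlation coefficient $\varrho$, the local limit theorem of Denisov and Wachtel [DW, Theorem 6] applies. It says that the probability of going between two fixed points in $n$ steps inside the quadrant is asymptotic to $\kappa n^{-1-\pi/\theta}$, where $\theta=\arccos(-\varrho)$. The constant $\kappa$ is positive if the walk from the first point, and the reversed walk from the second, can reach points arbitrarily far along the diagonal without leaving the quadrant.

Both conditions hold here. From $(1,1)$, use the steps $(1,0)$ and $(0,1)$. From $(2,1)$, the reversed walk can go to $(1,2j)$ and then to $(j,j)$.

Thus $A_n^*\asymp(27/2)^nn^{-1-\pi/\theta}$, where $\cos\theta=\sqrt{5/8}$ and so $\cos2\theta=1/4$. This proves part 1. By Niven's theorem on rational values of the cosine, $\theta/\pi$ is irrational. Lemma 4(b) applies.

### The pattern 120

Cut a word into blocks just before each strict left-to-right maximum. The word avoids $120$ exactly when each block avoids $120$ and has all its entries at least the previous maximum. The *rise* of a block is the amount by which it increases the maximum. A block of rise $r\ge1$ consists of its maximum followed by an arbitrary $120$-avoiding word over an alphabet of $r+1$ letters.

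Let $W_k(x)$ count $120$-avoiding words over $k$ letters by length. Put
$$Q=\sum_{r\ge1}xW_{r+1}(x)y^r,\qquad U=Q+\frac x{1-x}.$$
Nonempty $120$-avoiding words over $\{0,1,\dots\}$, weighted by $x^{\text{length}}y^{\max}$, have total weight $U/(1-Q)$. Hence $(1-y)U/x=1+U/(1-Q)$, and so
$$Q=\frac1{2(1-x)}\left(1-2x-\sqrt{\frac{(1-2x)^2-y}{1-y}}\right).$$
On the curve $y=(1-2x)^2$, $0<x<1/2$, this series converges and $Q<1/2$. Along the curve, $xy$ attains its maximum $2/27$ at $(x,y)=(1/6,4/9)$. Fix these values. Every member of $I_n(120)$ then has weight at least $(2/27)^n$.

The *slack* after a block is the length so far minus the maximum so far. In an inversion sequence, the next rise is at most this slack. Put $h=n^{2/3}$.

If all slacks are at most $h$, the maximum is at least $n-h$ and all rises are at most $h$. There are then at least $n/h-1$ blocks after the first. Such sequences have total weight at most $C2^{-n/h}$, so there are at most $C(27/2)^n2^{-n^{1/3}}$ of them.

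Otherwise, cut after the first block whose slack $Z$ exceeds $h$, say at length $l$. Weight the blocks before the cut using the point $(x',y')$ of the curve with $y'=ye^{-\lambda}$. For small $\lambda>0$, the total weight remains bounded and $x'y'\ge\frac2{27}e^{-C\lambda^2}$. Each such sequence now has weight at least
$$(x')^l(y')^{l-Z}\,x^{n-l}y^{n-l+Z}\ge(2/27)^n\exp(\lambda h-C\lambda^2n).$$
Taking $\lambda$ to be a small multiple of $n^{-1/3}$ completes the upper bound in part 2.

For the growth rate, we use Burstein's theorem [Bu]: the number of words of a given length over a given alphabet avoiding a permutation pattern of length three does not depend on the pattern. So at least $|I_N(210)|$ words of length $N$ over $\{0,\dots,N-1\}$ avoid $120$.

Begin with at least $N$ zeros, and append such words shifted up by $0,N,2N,\dots$ in turn. The result is a $120$-avoiding inversion sequence. Thus
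$$\liminf_n|I_n(120)|^{1/n}\ge|I_N(210)|^{1/N},$$
and the right side tends to $27/2$. This proves part 2, and Lemma 4(a) applies.

### The patterns 010, 011, 100, 101 and 110

An inversion sequence consisting of $k$ zeros followed by distinct positive entries avoids all five patterns. There are $k^{n-k}$ such sequences. Taking $k=\lfloor n/\log n\rfloor$ gives the lower bound in part 3.

For the upper bound, we choose a set $S$ of positions with distinct entries, such that $S$ and the entries on it leave at most $4^n$ possible sequences.

- For $011$, take the positive entries. The others are zero.
- For $100$, take the entries with a larger entry to their left. The others are weakly increasing.
- For $110$, take the entries with a smaller entry to their right. The others are weakly increasing.
- For $010$ and $101$, take the first occurrence of each value. The partition of positions by value is noncrossing, since $abab$ contains both patterns whenever $a\ne b$.

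If $|S|=n-k$, the $t$-th position of $S$ is at most $t+k$. Its entry therefore has at most $k+1$ possible values, given the earlier entries on $S$. Hence
$$|I_n(\omega)|\le8^n\max_k(k+1)^{n-k}\le(Cn/\log n)^n .$$

This proves part 3. It follows that the exponential generating function is entire of infinite order. An entire D-finite function has finite order, by Gronwall's inequality applied to its differential equation along rays. So these five sequences are not P-recursive. ∎

## References

- [APV] M. Albert, J. Pantone, V. Vatter, On the growth of merges and staircases of permutation classes, arXiv:1608.06969.
- [Ar] R. Arratia, On the Stanley–Wilf conjecture for the number of permutations avoiding a given pattern, *Electron. J. Combin.* 6 (1999), N1.
- [BE] J. Bloom, S. Elizalde, Pattern avoidance in matchings and partitions, arXiv:1211.3442.
- [B1] M. Bóna, Exact enumeration of 1342-avoiding permutations, *J. Combin. Theory Ser. A* 80 (1997), 257–272.
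- [B2] M. Bóna, The limit of a Stanley–Wilf sequence is not always rational, and layered patterns beat monotone patterns, arXiv:math/0403502.
- [B3] M. Bóna, Long increasing subsequences and non-algebraicity, arXiv:2310.13649.
- [BRS] A. Bostan, K. Raschel, B. Salvy, Non-D-finite excursions in the quarter plane, *J. Combin. Theory Ser. A* 121 (2014).
- [BB] N. Britt, N. Beaton, Completing the enumeration of inversion sequences avoiding triples of relations, arXiv:2512.21943.
- [Bu] A. Burstein, *Enumeration of words with forbidden patterns*, PhD thesis, University of Pennsylvania, 1998.
- [CL] J. N. Chen, Z. Lin, Combinatorics of the symmetries of ascents in restricted inversion sequences, arXiv preprint, December 2021.
- [CJS] A. Claesson, V. Jelínek, E. Steingrímsson, Upper bounds for the Stanley–Wilf limit of 1324 and other layered patterns, arXiv:1111.5736.
- [CCGI] N. Clisby, A. R. Conway, A. J. Guttmann, Y. Inoue, Classical length-5 pattern-avoiding permutations, *Electron. J. Combin.* 29(3) (2022), P3.14.
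- [CG] A. R. Conway, A. J. Guttmann, On the growth rate of 1324-avoiding permutations, arXiv:1405.6802.
- [CMSW] S. Corteel, M. Martinez, C. Savage, M. Weselcouch, Patterns in inversion sequences I, arXiv:1510.05434.
- [DW] D. Denisov, V. Wachtel, Random walks in cones, *Ann. Probab.* 43 (2015).
- [FR] S. Fischler, T. Rivoal, On the values of G-functions, *Comment. Math. Helv.* 89 (2014).
- [GP1] S. Garrabrant, I. Pak, Permutation patterns are hard to count, *Proc. SODA* 2016.
- [GP2] S. Garrabrant, I. Pak, Words in linear groups, random walks, automata and P-recursiveness, *J. Comb. Algebra* 1 (2017).
- [Ge] I. Gessel, Symmetric functions and P-recursiveness, *J. Combin. Theory Ser. A* 53 (1990).
- [Je] V. Jelínek, Dyck paths and pattern-avoiding matchings, *European J. Combin.* 28 (2007).
- [LP] M.-L. Lackner, A. Panholzer, Parking functions for mappings, *J. Combin. Theory Ser. A* 142 (2016).
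- [MS] T. Mansour, M. Shattuck, Pattern avoidance in inversion sequences, *Pure Math. Appl.* 25 (2015).
- [MT] A. Marcus, G. Tardos, Excluded permutation matrices and the Stanley–Wilf conjecture, *J. Combin. Theory Ser. A* 107 (2004).
- [NZ] J. Noonan, D. Zeilberger, The enumeration of permutations with a prescribed number of "forbidden" patterns, *Adv. Appl. Math.* 17 (1996).
- [Pa] J. Pantone, The enumeration of inversion sequences avoiding the patterns 201 and 210, arXiv:2310.19632.
- [Re] A. Regev, Asymptotic values for degrees associated with strips of Young diagrams, *Adv. Math.* 41 (1981).
- [Te] B. Testart, Completing the enumeration of inversion sequences avoiding one or two patterns of length 3, arXiv:2407.07701.
- [Ul] H. Úlfarsson, Protected tails and polynomial-time enumeration of permutations avoiding a direct sum of an increasing pattern and 231, arXiv:2609.15642.
- [Va] V. Vatter, An assortment of problems in permutation patterns: unimodality, equivalence, derangements, and sorting, arXiv:2602.16355.
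- [ZJ] P. Zinn-Justin, $q$-Difference equations for two classes of pattern avoiding permutations, arXiv:2608.09078.
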